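# Parameterization of genuine representations by factorizable gerbes on the Fargues–Fontaine curve

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction. 1. Background and conventions. 2. Construction of the gerbe. 3. Construction of the Satake category. 4. The dual group. 5. The $L$-group. 6. Construction of the parameters.

## Introduction

### 0.1. The problem

**0.1.1.** Let $E$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and let $G$ be a connected reductive group over $E$. Fix an integer $n$, invertible in $E$, such that $E$ contains all $n$-th roots of unity. Set $A=\mu_n(E)$.

A central extension $\kappa$ of $G$ by $\mathcal K_2$ produces, via the Hilbert symbol, a cover [BrDe]
$$1\to A\to \widetilde G\to G(E)\to 1.$$
Fix a prime $\ell\nmid np$, set $\mathsf e=\overline{\mathbb Q}_\ell$, and choose $\sqrt q\in\mathsf e$ and an embedding $\zeta:A\to\mathsf e^\times$. A smooth representation of $\widetilde G$ is *genuine* if $A$ acts by $\zeta$. The Langlands program for covers [We] predicts that irreducible genuine representations have $L$-parameters.

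**0.1.2.** Over function fields, one passes from $\kappa$ to a factorizable gerbe on the affine Grassmannian, and from there to a Satake equivalence and to parameters.

The first step is the subject of [Ga], whose main conjecture was proved in [TZ] and [Zh3]. The Satake equivalence is due to [FL], [Re], [GL] and [Zh2]. For the parameters, see [Laf, §14], [GeLa] and [Zh2].

Over $p$-adic fields, the published constructions that we know concern particular groups or particular representations; see, e.g., [We] and [LZ].

**0.1.3.** In this paper we carry out all three steps on the Fargues–Fontaine curve. The group need not be split, quasi-split or tamely ramified, and $p$ may divide $n$. For $n=1$, this is the theory of Fargues and Scholze [FS].

### 0.2. The results

**0.2.1.** Let $\Gamma$ and $W_E$ be the Galois and Weil groups of $E$. Let $\Lambda$ be the absolute coweight lattice of $G$. Let $Q$ be the quadratic form on $\Lambda$ attached to $\kappa$, and $b$ its bilinear form. For a coroot $\alpha$, with root $\check\alpha$, set
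$$\Lambda^\sharp=\{\lambda\mid b(\lambda,\Lambda)\subset n\mathbb Z\},\qquad n_\alpha=n/\gcd(n,Q(\alpha)).$$
The *metaplectic dual group* $H$ has weights $\Lambda^\sharp$, roots $n_\alpha\alpha$ and coroots $\check\alpha/n_\alpha$.

We attach to $\kappa$ compatible gerbes on $\operatorname{Bun}_G$ and on the local Hecke stacks of the curve. Let $\operatorname{Sat}(E')$ be the resulting category of twisted spherical perverse sheaves over a finite separable extension $E'$.

**Theorem 0.2.2.**

(a) *For $E'$ large enough, there is a symmetric monoidal equivalence $\operatorname{Sat}(E')\simeq\operatorname{Rep}(H\times W_{E'})$.*

(b) *Let $\operatorname{Sat}^{\rm fin}(E)\subset\operatorname{Sat}(E)$ consist of the objects on which $W_{E'}$ acts through a finite quotient. Then $\operatorname{Sat}^{\rm fin}(E)\simeq\operatorname{Rep}({}^LH)$ for an extension*
$$1\to H\to{}^LH\to\Gamma\to1.$$
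*This extension comes from a finite quotient of $\Gamma$ and induces the natural action on the based root datum.*

**0.2.3.** The outer action does not determine this extension, so we have to identify it. The *usual* twisted affine Grassmannian of $G$ over $E$, built from $E(\!(\xi)\!)$, gives in the same way an extension ${}^LH^{\rm cl}$. This is the metaplectic dual datum of [GL] and [Zh2], viewed as a group.

Let $z\in H$ be the central element with $\lambda(z)=(-1)^{2Q(\lambda)/n}$. For $n$ even, let $\widetilde\Gamma$ be the extension of $\Gamma$ by $\{\pm1\}$ defined by the square roots of the conormal line of the curve.

**Theorem 0.2.4.** *For $n$ odd, ${}^LH\simeq{}^LH^{\rm cl}$. For $n$ even,*
$${}^LH\simeq({}^LH^{\rm cl}\times_\Gamma\widetilde\Gamma)/\langle(z,-1)\rangle,$$
*and the class of $\widetilde\Gamma$ is the symbol $(-1,-1)$. In particular, ${}^LH\simeq{}^LH^{\rm cl}$ unless $E$ has odd degree over $\mathbb Q_2$.*

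**0.2.5.** An *$L$-parameter* is a continuous homomorphism $W_E\to{}^LH(\mathsf e)$ over $\Gamma$, up to $H$-conjugacy.

**Theorem 0.2.6.** *There is a unique map $\pi\mapsto\varphi_\pi$ from irreducible genuine representations of $\widetilde G$ to semisimple $L$-parameters with the following two properties.*

(a) *If $\pi$ is $\ell$-adically integral, the excursion operators on $\operatorname{Bun}_G$ act on $\pi$ through $\varphi_\pi$.*

(b) *Let $f$ be a regular function on $({}^LH)^r$, invariant under $H$-conjugation, and let $w_i\in W_E$. Then $\pi\mapsto f(\varphi_\pi(w_1),\dots,\varphi_\pi(w_r))$ is given by an element of the Bernstein center.*

*This map is compatible with unramified twists and with normalized parabolic induction.*

**Remark 0.2.7.** We prove nothing about the image or the fibers of this map. The group $\widetilde\Gamma$ plays the role of Weissman's meta-Galois group, but we do not compare ${}^LH$ directly with the construction in [We].

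### 0.3. Plan of the paper

**0.3.1.** In Sect. 2 we construct the gerbes, and show that in algebraic families they agree with the usual ones.

In Sects. 3 and 4 we prove Theorem 0.2.2. The proof in [FS] uses hyperbolic localization and a degeneration to the Witt vector Grassmannian, where the decomposition theorem is available. When $p\mid n$, our construction of the gerbe does not extend to that degeneration. We use neither tool. Exactness of constant terms will follow from rigidity, and semisimplicity from a bound on the growth of the standard objects.

Theorems 0.2.4 and 0.2.6 are proved in Sects. 5 and 6.

**0.3.2.** The overall strategy is that of [FS] and [Laf], and the Tannakian argument follows [MV] as far as it can. We also borrow galleries from [GaLi], monodromic Iwahori sheaves from [LY], and the filtration on Eisenstein series from [BG] (see [Ha] for the Fargues–Fontaine curve).

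The use of a degree four étale class comes from [GL], [Ga] and [Zh1]. It is applied to isocrystals in [SZ]. A twist by square roots of the canonical bundle appears in [Zh2]. We understand that T. Feng, I. Gaisin, N. Imai, T. Koshikawa and Y. Zhao have announced a program to extend [FS] to covers; we have not seen a written account.

## 1. Background and conventions

### 1.1. The geometric objects

**1.1.1.** We work with v-stacks over $*=\operatorname{Spd}\overline{\mathbb F}_q$. Let $\overline E$ be a separable closure of $E$, with completion $C$. We write $X_S$ for the curve and $X_S^{\rm alg}$ for its schematic version. Set
$$\operatorname{Div}_{E'}=[\operatorname{Spd}C/W_{E'}],\qquad\operatorname{Div}=\operatorname{Div}_E.$$

A map $S\to\operatorname{Div}^I$ defines a divisor $D\subset X_S$, with completed ring $B^+(S)$. The local Hecke stack $\operatorname{Hk}^I=L^+G\backslash\operatorname{Gr}^I$ classifies pairs of $G$-bundles $\mathcal P_0,\mathcal P_1$ on $\operatorname{Spec}B^+(S)$, identified away from $D$. We omit $I$ when it is a singleton.

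**1.1.2.** Let $E'$ split $G$. Choose a torus $T$ and opposite Borel subgroups $B$ and $B^-=TN^-$. Set $d_\lambda=\langle2\check\rho,\lambda\rangle$, where $2\check\rho$ is the sum of the positive roots.

We denote by $\xi$ a local equation of $D$, by $\operatorname{Gr}^\lambda$ the Schubert cells, and by $S_\nu$ the $LN^-$-orbit of $\xi^\nu$. The superscript "cl" refers to the usual objects built from $\overline E[\![\xi]\!]$.

### 1.2. Sheaves

**1.2.1.** Let $O$ be the ring of integers in a large finite extension of $\mathbb Q_\ell$. For an $A$-gerbe $\mathcal G$ on $Y$, take the $\ell$-adically complete étale $O$-sheaves on its total space [Sch], and the direct summand on which $A$ acts by $\zeta$. Invert $\ell$ and pass to the colimit over $O$. We denote the result by $D(Y)_{\mathcal G}$. Accordingly, representations of Weil groups are continuous and admit invariant lattices.

We only take direct images when the gerbe is pulled back from the target. So base change and the projection formula are those of [Sch]. Gerbes are étale-locally trivial, so universal local acyclicity (ULA) makes sense for twisted sheaves.

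**1.2.2.** We use the following facts.

(a) [FS, §IV.2] The ULA property is v-local on the base. It is preserved by proper direct images and by twisted products. If $F$ is ULA for $f$, then so is its relative dual $\mathbb DF$. This dual commutes with base change, $\mathbb D\mathbb DF=F$, and $\mathcal Hom(F,f^!K)\simeq\mathbb DF\otimes f^*K$.

(b) [Sch, Theorem 19.5], [FS, §IV.7] For coefficients of torsion prime to $p$ and any small v-stack $Y$, pullback is fully faithful along $Y\times\operatorname{Spd}C\to Y$ and along $Y\times\operatorname{Div}^I\to Y\times[*/W_E^I]$.

(c) [FS, §VI.4] Dividing by the trivial action of a pro-unipotent group, such as $L^+N^-$ or a congruence subgroup of $L^+G$, does not change the category of sheaves.

(d) [FS, §VI.3] For a parabolic $P$, the map $\operatorname{Gr}_P^I\to\operatorname{Gr}_G^I$ is bijective on geometric points. It stratifies $\operatorname{Gr}_G^I$ according to the degree.

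## 2. Construction of the gerbe

### 2.1. The trace map

**Lemma 2.1.1.** *The v-sheaf $S\mapsto R\Gamma(X_S,A(1))$ is constant with value $R\Gamma(E,A(1))$.*

*Proof.* Pullback gives a map, which we test on strictly totally disconnected $S$. The diamond $Y=(S\times_{\mathbb F_q}\operatorname{Spd}C)/\varphi_S$ is a $\Gamma$-torsor over $X_S$, and is quasi-compact and quasi-separated. So it suffices to show that $R\Gamma(Y,\mathbb F_r)=C(\pi_0S,\mathbb F_r)$ for each prime $r\mid n$.

Let $r\ne p$. By 1.2.2(b), the cohomology before dividing by $\varphi_S$ is $C(\pi_0S\times\widehat{\mathbb Z},\mathbb F_r)$. Frobenius translates $\widehat{\mathbb Z}$, and the claim follows.

Let $r=p$. Write $C^\flat$ as a completed algebraic closure of $F_0=\mathbb F_q(\!(t)\!)$. Then $Y$ is the base change to $C^\flat$ of the curve for $F_0$. The structure sheaf of that curve has cohomology $C(\pi_0S,F_0)$, in degree $0$ [FS, Proposition II.2.5]. Since $C^\flat$ is an orthonormalizable Banach space over $F_0$, we get $R\Gamma(Y,\mathcal O)=C(\pi_0S,C^\flat)$. Now apply the Artin–Schreier sequence. ∎

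**2.1.2.** Composing with the invariant map $H^2(E,A(1))\simeq A$, we obtain
$$\operatorname{Tr}:R\Gamma(X_S^{\rm alg},A(1))[2]\to R\Gamma(X_S,A(1))[2]\to R\Gamma(S,A).$$

The division algebra of invariant $1/n$ pulls back to $\mathcal End(\mathcal O(\pm1/n))$. Hence $\operatorname{Tr}c_1(\mathcal O(1))=\pm1$ modulo $n$; cf. [Fa]. We fix the sign of the invariant map, and with it that of the Hilbert symbol, so that this trace is $1$.

### 2.2. The global and local gerbes

**2.2.1.** The Galois symbol turns $\kappa$ into a based map $c:BG\to B^4_{\rm et}A(1)$; see [Ga, §6.3] and, over $E$, [Zh1]. Its restriction to $BT_{\overline E}$ is $Q$ modulo $n$, up to a universal sign. We define a gerbe on $\operatorname{Bun}_G$ by
$$\mathcal G(\mathcal P)=\operatorname{Tr}c(\mathcal P).$$

On the open stratum $[*/G(E)]$, bundles are locally pulled back from $\operatorname{Spec}C(|S|,E)$. So there the gerbe is the central extension obtained by evaluating $c$ on $E$-points and applying the invariant map. By [Zh1], this extension is $\widetilde G$.

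**2.2.2.** For a point of $\operatorname{Hk}^I$, the difference $c(\mathcal P_0)-c(\mathcal P_1)$ is a cocycle supported on $D$. Formal gluing for étale cohomology [BM] gives
$$R\Gamma_D(\operatorname{Spec}B^+(S),A(1))\simeq R\Gamma_D(X_S^{\rm alg},A(1)).$$
Applying $\operatorname{Tr}$, we obtain a gerbe $\mathcal G(\mathcal P_0,\mathcal P_1)$ on $\operatorname{Hk}^I$.

Additivity of the trace gives the following coherent compatibilities.

- We have $\mathcal G(\mathcal P_0,\mathcal P_2)=\mathcal G(\mathcal P_0,\mathcal P_1)\otimes\mathcal G(\mathcal P_1,\mathcal P_2)$.
- The gerbe factorizes when $D$ is a disjoint union.
- For global bundles, $\mathcal G(\mathcal P_0)=\mathcal G(\mathcal P_0,\mathcal P_1)\otimes\mathcal G(\mathcal P_1)$.

If $P$ is a parabolic with Levi quotient $M$, then $BP\to BM$ is an isomorphism on cohomology. Hence all the gerbes for $P$ are pulled back from those for $M$.

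### 2.3. Comparison with algebraic residues

**2.3.1.** Let $Y_0$ be a regular divisor in a regular algebraic stack $Y$ over $E$. Take two $G$-bundles on $Y$, identified away from $Y_0$. By purity, the difference of their classes is the Gysin image of an $A$-gerbe on $Y_0$, which we call the *residue*. The classical gerbe $\mathcal G^{\rm cl}$ is such a residue.

**Lemma 2.3.2.** *Let $D$ have degree one, and let $\operatorname{Spec}B^+(S)\to Y$ pull $Y_0$ back to $D$. Then the gerbe of the induced point of $\operatorname{Hk}$ is canonically the pullback of the residue.*

*Proof.* Gysin maps commute with pullback of Cartier divisors. So we must show that the composite
$$R\Gamma(D,A)\to R\Gamma_D(\operatorname{Spec}B^+(S),A(1))[2]\to R\Gamma(S,A)$$
is the restriction map. After sheafification in $S$, it is an endomorphism of the constant sheaf $A$. At a geometric point it is multiplication by $\operatorname{Tr}c_1(\mathcal O(D))=1$. ∎

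**2.3.3.** On $BT\times[\mathbb A^1/\mathbb G_m]$, consider the universal $T$-bundle and its modification by $\nu\in\Lambda$. Expanding the quadratic form, we see that the residue has class
$$(\pm b(\nu,-),\ \pm Q(\nu))\in H^2(B(T\times\mathbb G_m)_{\overline E},A)=\operatorname{Hom}(\Lambda\oplus\mathbb Z,\mathbb Z/n).\tag{2.1}$$
The signs do not depend on $\nu$. Classically, this $\mathbb G_m$ is the group of loop rotations.

**2.3.4.** Over $\operatorname{Spd}C$, each stratum of $\operatorname{Hk}$, or of its Iwahori version, has the form $BL^+\mathbf S$. Here $\mathbf S$ is a smooth Bruhat–Tits group scheme whose special fiber $\mathbf S_0$ is connected, with maximal torus $T$. By Lemma 2.3.2, the gerbe comes from $B\mathbf S_0$, so it is determined by its restriction to $BT$.

Connected groups act trivially on stalks. Hence, by (2.1), the stratum $\operatorname{Hk}^\lambda$ carries no non-zero twisted sheaves unless $\lambda\in\Lambda^\sharp$.

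For $\lambda\in\Lambda^\sharp$, the gerbe on this stratum comes from a gerbe on $\operatorname{Div}_{E'}$, which is multiplicative in $\lambda$. Since $H^2(\operatorname{Div}_{E'},A)=H^2(E',A)$, all these gerbes become trivial once $E'$ is large enough. A trivialization gives a rank one twisted local system $\mathcal L_\lambda$ on $\operatorname{Hk}^\lambda$.

**2.3.5.** Let $T'$ be a torus over $\overline E$, and fix $\xi$ over $\operatorname{Spd}C$. An element of $G(\mathcal O(T')(\!(\xi)\!))$ defines maps $T'\to\operatorname{Gr}^{\rm cl}$ and $L^+T'\to\operatorname{Gr}$. Lemma 2.3.2 identifies the two gerbes on $L^+T'$, compatibly with the trivializations above.

A non-trivial Kummer torsor on $T'$ stays non-trivial on $L^+T'$, because $L^+$ of any torus is connected.

## 3. Construction of the Satake category

Let $D_c\subset D(\operatorname{Hk}\times_{\operatorname{Div}}\operatorname{Div}_{E'})_{\mathcal G}$ consist of the objects with bounded support and perfect stalks. The assertions of this section can be checked after enlarging $E'$, so we take $E'$ as in 2.3.4.

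### 3.1. Local acyclicity and duals

**Proposition 3.1.1.** *Every object of $D_c$ is ULA on $\operatorname{Gr}$ over $\operatorname{Div}_{E'}$.*

*Proof.* We work over $\operatorname{Spd}C$. It suffices to treat the extension by zero of $\mathcal L_\lambda$ from one Iwahori orbit.

Each $\chi\in\operatorname{Hom}(\Lambda,\mathbb Z/n)$ defines a gerbe $\mathcal K_\chi$ on $BT$, and hence on the stack of Iwahori torsors. Let $w$ lie in the extended affine Weyl group. By 2.3.4, there is a unique $\chi'$ such that
$$\mathcal K_{\chi'}(\mathcal P_0)^{-1}\otimes\mathcal G(\mathcal P_0,\mathcal P_1)\otimes\mathcal K_\chi(\mathcal P_1)$$
is trivial on the stratum $w$. Let $\delta_{w,\chi}$ be the extension by zero of the resulting rank one sheaf.

For a simple reflection, we have a gerbe on $\mathbb P^1_C$ trivialized on $\mathbb A^1_C$. Such pairs are classified by $H^2_\infty(\mathbb P^1_C,A)=\mathbb Z/n$, by comparison with algebraic étale cohomology [Hu, §3.8]. This only requires $n$ to be invertible in $C$. So, near $\infty$, our sheaf is a Kummer sheaf extended by zero. It is a summand of the direct image of $j_!\mathsf e$ under $t\mapsto t^n$, and is therefore ULA.

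A reduced word expresses any $\delta_{w,\chi}$ as a convolution of such sheaves and a skyscraper sheaf. So $\delta_{w,\chi}$ is ULA by 1.2.2(a). Finally, take $\chi=0$ and $w$ minimal in its coset, and push forward to $\operatorname{Gr}$. ∎

**3.1.2.** Thus relative duality exchanges the categories $D_c$ for $\mathcal G$ and $\mathcal G^{-1}$. The $!$- and $*$-extensions and restrictions along strata preserve $D_c$.

We glue the perverse t-structure as usual: $F\in{}^pD^{\le0}$ if its stalks on $\operatorname{Gr}^\lambda$ lie in degrees $\le-d_\lambda$. Its heart is $\operatorname{Sat}(E')$. From $\mathcal L_\lambda[d_\lambda]$ we obtain the standard, simple and costandard objects
$$\Delta_\lambda\twoheadrightarrow\operatorname{IC}_\lambda\hookrightarrow\nabla_\lambda.$$

By 2.2.2, convolution $\star$ is defined, and it preserves $D_c$ by 1.2.2(a). Let $\operatorname{sw}$ exchange the two bundles, and set $F^\vee=\operatorname{sw}^*\mathbb DF$. Properness of supports and the formula in 1.2.2(a) show that $F^\vee\star-$ is right adjoint to $F\star-$, compatibly with right convolution. So $D_c$ is rigid, and $F\mapsto F^\vee$ exchanges ${}^pD^{\le0}$ and ${}^pD^{\ge0}$.

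### 3.2. Semi-infinite orbits

**3.2.1.** We work over $\operatorname{Spd}C$. The gerbe on $S_\nu$ is pulled back from the point $\xi^\nu$. So on $S_\nu\cap\operatorname{Gr}^\lambda$ the sheaf $\mathcal L_\lambda$ becomes the local system of an $A$-torsor. Set
$$h_{\lambda,\nu}=H_c^{d_\lambda-d_\nu}(S_\nu\cap\operatorname{Gr}^\lambda,\mathcal L_\lambda).$$
Let $W_G$ be the Weyl group, and $\check V^\lambda$ the irreducible representation of the *ordinary* dual group.

**Proposition 3.2.2.** *Let $\lambda\in\Lambda^\sharp$ be dominant.*

(a) *The cohomology vanishes above degree $d_\lambda-d_\nu$, and $\sum_\nu\dim h_{\lambda,\nu}\le\dim\check V^\lambda$.*

(b) *If $h_{\lambda,\nu}\ne0$, then $\nu$ is a weight of $\check V^\lambda$, it lies in $\Lambda^\sharp$, and $Q(\nu)\equiv Q(\lambda)\bmod n$.*

(c) *For $\nu\in W_G\lambda$, the space $h_{\lambda,\nu}$ is a line.*

(d) *Let $\lambda\in2n\Lambda$, let $\alpha$ be simple, and let $0<j<\langle\check\alpha,\lambda\rangle$. Then $h_{\lambda,\lambda-j\alpha}$ is a line if $n_\alpha\mid j$, and is zero otherwise.*

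*Proof.* (a) Each Iwahori orbit is a space of minimal galleries. Stratify it by the $LN^-$-orbits of the successive chambers. On the projective line of chambers through a panel, these orbits cut out a point and its complement. Hence $S_\nu\cap\operatorname{Gr}^\lambda$ is stratified by towers of v-locally trivial fibrations with fibers $\mathbb A^1$ or $\mathbb G_m$.

The same combinatorics stratifies the classical intersection. By [MV, Theorem 3.2 and §7], the pieces have dimension at most $(d_\lambda-d_\nu)/2$, and the number of pieces of this dimension is the multiplicity of $\nu$ in $\check V^\lambda$. Each piece is connected and cohomologically smooth. Its top cohomology is a line if the torsor is trivial on it, and is zero otherwise.

(b) Each classical piece is stable under $T\times\mathbb G_m$. The equivariant gerbes on $\operatorname{Gr}^{{\rm cl},\lambda}$ and $S_\nu^{\rm cl}$ are pulled back from $B(T\times\mathbb G_m)$, with the classes (2.1) for $\lambda$ and $\nu$. So our torsor pulls back, along any orbit map, to the Kummer torsor given by the difference of these classes. If the difference is non-zero, 2.3.5 shows that the torsor is non-trivial on the corresponding piece of $\operatorname{Gr}$.

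(c) The intersection is a single $L^+N^-$-orbit with connected stabilizer, and the torsor is equivariant.

(d) Set $\nu=\lambda-j\alpha$. As in the classical case, the intersection lies in the Grassmannian of the Levi subgroup of $\alpha$. A computation with $2\times2$ matrices identifies it with
$$\{\xi^\nu x_{-\check\alpha}(y\xi^{-j})\mid y\in(B^+/\xi^j)^\times\},$$
where $x_{-\check\alpha}$ parameterizes the root subgroup. This is connected and smooth of dimension $j$.

By 2.3.5, it suffices to find the class $a\in\mathbb Z/n$ of the classical torsor on $\{y\in\mathbb G_m\}$. The element $\alpha(t)$ multiplies $y$ by $t^{-2}$. So the argument in (b) gives
$$2a=\pm b(j\alpha,\alpha)=\pm2jQ(\alpha).$$
If $n$ is odd, divide by $2$. If $n$ is even, then $2n$ is invertible in $E$, and we run the same classical computation modulo $2n$. In both cases $a=\pm jQ(\alpha)$ in $\mathbb Z/n$. ∎

### 3.3. Constant terms

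**3.3.1.** Let $P\supset B^-$ be a parabolic with Levi quotient $M$. Define $\operatorname{CT}_P$ by $*$-pullback and $!$-pushforward along
$$\operatorname{Gr}_G\leftarrow\operatorname{Gr}_P\to\operatorname{Gr}_M,$$
followed on the component $\theta$ by $[-d](-d/2)$, where $d=\langle2\check\rho-2\check\rho_M,\theta\rangle$. The result is a twisted sheaf on $\operatorname{Hk}_M$. These functors are transitive. For $P=B^-$ we write $\operatorname{CT}=\bigoplus_\nu\operatorname{CT}_\nu$.

**Lemma 3.3.2.** *For $F\in D_c$, the complex $\operatorname{CT}(F)$ has perfect stalks, and is non-zero if $F\ne0$. It lies in degrees $\le0$ if and only if $F\in{}^pD^{\le0}$.*

*Proof.* Take $\mu\in n\Lambda$ very dominant. Each point in the support of $F$ can be written as $u\xi^{\nu'}$, with $u\in LN^-$ fixing $\xi^{\nu+\mu}$. Its position relative to $\xi^{\nu+\mu}$ is therefore $\mu$ exactly when $\nu'=\nu$. On this locus $\mathcal L_\mu$ is trivial, as in 3.2.2(c). Hence, up to shift and twist,
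$$\operatorname{CT}_\nu(F)\simeq(F\star j_{\mu!}\mathcal L_\mu)_{\xi^{\nu+\mu}},\tag{3.1}$$
where $j_\mu$ is the inclusion of the stratum. The right side is perfect.

If $F\in{}^pD^{\le0}$, the bound on $\operatorname{CT}(F)$ is 3.2.2(a). If $\lambda$ is maximal in the support of $F$, then $\operatorname{CT}_\lambda(F)$ is its shifted stalk at $\xi^\lambda$. This gives the non-vanishing. It also gives the converse bound, by induction applied to the cone of $j_{\lambda!}j_\lambda^*F\to F$. ∎

**3.3.3.** For $F_1,\dots,F_r\in D_c$, let $F_1\circledast\dots\circledast F_r$ be their convolution with independent legs. It is ULA over $\operatorname{Div}_{E'}^r$. It is the exterior product where the legs are distinct in $\operatorname{Div}$, and it is $F_1\star\dots\star F_r$ on the diagonal.

When $P$ is only defined over $E'$, we restrict to the open locus where legs that agree in $\operatorname{Div}$ agree in $\operatorname{Div}_{E'}$. There $B^+$ is an $E'$-algebra.

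Stratify the convolution space by the degrees $\theta_i$ of the successive $P$-modifications, and integrate one step at a time. By 1.2.2(c) and (d), we obtain:

$(*)$ *The complex $\operatorname{CT}_P(F_1\circledast\dots\circledast F_r)$ has a finite filtration with graded pieces $\operatorname{CT}_P^{\theta_1}(F_1)\circledast\dots\circledast\operatorname{CT}_P^{\theta_r}(F_r)$. It splits canonically where the legs are distinct.*

Together with Lemma 3.3.2, this shows that $\star$ is right t-exact. By 3.1.2, it is t-exact. So $\operatorname{Sat}(E')$ is a rigid monoidal abelian category.

### 3.4. Fusion

**Lemma 3.4.1.** *Let $F$ and $F'$ be $\circledast$-products of perverse sheaves. Restriction to the locus of distinct legs is bijective on $\operatorname{Hom}(F,F')$ and injective on $\operatorname{Ext}^1(F,F')$.*

*Proof.* Stratify the complement by the pattern of coincidences. Each stratum $i:Z\to\operatorname{Div}_{E'}^r$ is cohomologically smooth, of some codimension $m\ge1$. By 1.2.2(a), $i^!F'$ is a twist of $i^*F'[-2m]$.

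Over $Z$, the sheaves $i^*F$, $i^*F'$ and their relative duals are exterior products of perverse sheaves. So they satisfy the support and cosupport conditions for products of Schubert cells, and $\operatorname{Ext}^{<0}(i^*F,i^*F')=0$. Hence $R\operatorname{Hom}(i^*F,i^!F')$ lies in degrees $\ge2$. ∎

The lemma shows that $\circledast$ is canonically independent of the order of the factors. Restricting to the diagonal, we make $\operatorname{Sat}(E')$ symmetric monoidal.

**Proposition 3.4.2.** *The functor $\operatorname{CT}_P$ preserves $D_c$ and is t-exact. On perverse sheaves it commutes with $\circledast$. In particular it is monoidal, and symmetric up to the Koszul signs of the shifts.*

*Proof.* First let $P=B^-$, and take cohomology sheaves in $(*)$. By Lemma 3.4.1 for $T$, the connecting maps vanish and the extensions split canonically. So $F\mapsto\mathcal H^*\operatorname{CT}(F)$ is a monoidal functor from $\operatorname{Sat}(E')$ to graded objects, and it preserves duals. By Lemma 3.3.2, both $\mathcal H^*\operatorname{CT}(F)$ and its dual lie in degrees $\le0$. Hence they lie in degree $0$.

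For general $P$, use transitivity. The induction on the support from Lemma 3.3.2, applied to $M$, shows that $\operatorname{CT}_P(F)$ has perfect stalks. The functor $\operatorname{CT}$ for $M$ is t-exact and conservative, so $\operatorname{CT}_P$ is t-exact. Finally, Lemma 3.4.1 for $M$ splits $(*)$. ∎

### 3.5. The sign rule

**3.5.1.** For $T$, the Satake category is the sum over $\nu\in\Lambda^\sharp$ of copies of $\operatorname{Rep}(W_{E'})$. Let $\epsilon(\nu)=\pm1$ be the self-braiding of a rank one object of degree $\nu$. It is a character of $\Lambda^\sharp$.

The sign $\epsilon(\nu)$ is computed from the pullback of $c$ along $\nu:B\mathbb G_m\to BT$. Geometrically, that pullback is determined by $Q(\nu)\bmod n$. Hence so is $\epsilon(\nu)$.

**3.5.2.** Call $(-1)^{d_\nu}\epsilon(\nu)$ the *parity* of $\nu$. By exactness, $\operatorname{CT}_\nu(\Delta_\lambda)$ is a Tate twist of $h_{\lambda,\nu}$. By 3.2.2(b), all weights of $\Delta_\lambda$ have the parity of $\lambda$.

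The simple objects are the $\operatorname{IC}_\lambda\otimes U$, with $U$ an irreducible representation of $W_{E'}$. A non-split extension of two of them with different $\lambda$ is, up to duality, a quotient of some $\Delta_\lambda\otimes U$. Therefore $\operatorname{Sat}(E')$ is the direct sum of its even and odd parts. This decomposition is Galois-stable, since parity depends only on $d_\lambda$ and $Q(\lambda)$.

From now on, we change the commutativity constraint by a sign on pairs of odd objects, for $G$ and for all its Levi subgroups. The functors $\operatorname{CT}_P$ become symmetric monoidal. Since $\Lambda^\sharp$ is free, the category for $T$ becomes $\operatorname{Rep}(T_H\times W_{E'})$, where $T_H$ is the torus with characters $\Lambda^\sharp$.

## 4. The dual group

In this section we prove Theorem 0.2.2.

### 4.1. The reductive quotient

**4.1.1.** The functor $\operatorname{CT}$ is a fiber functor on $\operatorname{Sat}(E')$. Let $\mathbf W$ be the Tannakian group of the subcategory $\operatorname{Rep}(W_{E'})$ of objects supported at the origin. The full Tannakian group has the form $H'\rtimes\mathbf W$, and it receives a map from $T_H\times\mathbf W$.

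Each $\operatorname{IC}_\lambda$ is semisimple over the normal subgroup $H'$. For every $U$, we have
$$\operatorname{Hom}_{\mathbf W}(U,\operatorname{Hom}_{H'}(\operatorname{IC}_\lambda,\operatorname{IC}_\mu))=\operatorname{Hom}(U\otimes\operatorname{IC}_\lambda,\operatorname{IC}_\mu).$$
So the $\operatorname{IC}_\lambda$ are irreducible and distinct over $H'$, and they exhaust its irreducible representations.

By Proposition 3.2.2, the weights of $\operatorname{IC}_\lambda$ lie in the convex hull of $W_G\lambda$. The vertices occur once each, because they occur once in $\Delta_\lambda$ and in none of its other constituents.

**4.1.2.** The torus $T_H$ maps trivially to any finite quotient of $H'$. Such a quotient therefore has no non-trivial irreducible representation, and $H'$ is connected.

The maximal pro-reductive quotient $H^{\rm red}$ of $H'$ is of finite type. Indeed, the dominant elements of $\Lambda^\sharp$ form a finitely generated monoid, and $\operatorname{IC}_{\lambda+\mu}$ occurs in $\operatorname{IC}_\lambda\star\operatorname{IC}_\mu$.

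Choose a maximal torus of $H^{\rm red}$ containing $T_H$, and a Borel subgroup for which the cocharacter $2\check\rho$ is dominant. Restriction of highest weights is then an additive bijection onto the dominant elements of $\Lambda^\sharp$. Hence $T_H$ is a maximal torus. Comparing the vertices of the weight polytopes, we see that the Weyl group of $H^{\rm red}$ is $W_G$.

### 4.2. Semisimplicity

**Proposition 4.2.1.** *We have $\Delta_\lambda=\operatorname{IC}_\lambda=\nabla_\lambda$, and $H'$ is reductive.*

*Proof.* Let $v$ span the $\lambda$-weight space of $\Delta_\lambda$. Its line is $\mathbf W$-stable, and $\Delta_\lambda$ has no non-zero quotient supported on the boundary. So $v$ generates $\Delta_\lambda$ over $H'$.

Let $\overline H$ be the image of $H'$ in $GL(\Delta_\lambda)$, and let $Z\subset\mathbb P(\Delta_\lambda)$ be the orbit of $[v]$. Let $r$ be the number of reflections in $W_G$ that move $\lambda$.

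The dimension of the span of $\overline H\cdot v^{\otimes m}$ is the Hilbert function of $\overline Z$, so it grows like $m^{\dim Z}$. By adjunction on the open stratum, this span lies in the image of a map from a twist of $\Delta_{m\lambda}$ to $\Delta_\lambda^{\star m}$. By 3.2.2(a) and the Weyl dimension formula,
$$\dim\operatorname{CT}(\Delta_{m\lambda})\le\dim\check V^{m\lambda}=O(m^r).$$
Hence $\dim Z\le r$.

On the other hand, $Z$ maps onto the highest weight orbit in $\mathbb P(\operatorname{IC}_\lambda)$, which has dimension $r$ by 4.1.2. So this map has finite fibers. The unipotent radical of $\overline H$ is connected and preserves these fibers. It therefore fixes $[v]$, and hence $v$. Being normal, it acts trivially on $\Delta_\lambda$.

Thus $\Delta_\lambda$ is semisimple and is generated by a weight space of dimension one. So it is irreducible, and by duality so is $\nabla_\lambda$.

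Now let $F$ be perverse, with $\lambda$ maximal in its support. Adjunction gives maps $\Delta_\lambda\otimes U\to F\to\nabla_\lambda\otimes U$ whose composite is an isomorphism. By induction, $F=\bigoplus\operatorname{IC}_\lambda\otimes U_\lambda$. Hence $H'=H^{\rm red}$. ∎

### 4.3. End of the proof

**4.3.1.** By 4.1.2, the simple roots of $H'$ are positive multiples of the simple coroots $\alpha$. Take $\lambda\in2n\Lambda$ very dominant. By Propositions 3.2.2(d) and 4.2.1, the first weight of $\operatorname{IC}_\lambda$ below $\lambda$ in the direction of $\alpha$ is $\lambda-n_\alpha\alpha$. So the simple roots are the $n_\alpha\alpha$. The reflections determine the coroots, and $H'=H$.

**4.3.2.** The group $\mathbf W$ centralizes $T_H$, so its action on $H$ is determined by the characters of the simple root spaces. The root space of $-n_\alpha\alpha$ is
$$\operatorname{Hom}(\operatorname{CT}_\lambda(\operatorname{IC}_\lambda),\operatorname{CT}_{\lambda-n_\alpha\alpha}(\operatorname{IC}_\lambda)).$$
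The variety in 3.2.2(d) has dimension $n_\alpha$, and the Tate twist of its top cohomology is cancelled by the normalization in 3.3.1. What remains is the action of $W_{E'}$ on the trivializations of an $A$-torsor. It becomes trivial after enlarging $E'$.

So the Tannakian group is $H\times\mathbf W$, and $W_{E'}$ acts trivially on $\operatorname{IC}_\lambda(d_\lambda/2)$. This proves (a).

**4.3.3.** It follows that $\operatorname{Sat}^{\rm fin}(E)$ consists of the objects that become sums of $\operatorname{IC}_\lambda(d_\lambda/2)$ over some finite extension. It is a Tannakian category containing $\operatorname{Rep}(\Gamma)$. Let ${}^LH$ be its group.

By Galois descent, the preimage of $\operatorname{Gal}(\overline E/E')$ in ${}^LH$ is $H\times\operatorname{Gal}(\overline E/E')$. An element $\gamma\in\Gamma$ carries $\operatorname{IC}_\lambda$ to $\operatorname{IC}_{\gamma\lambda}$, which determines the outer action. Any representation that is faithful on $H$ descends the extension to a finite quotient of $\Gamma$. This proves (b). ∎

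**4.3.4.** If $P$ is defined over $E$, then $\operatorname{CT}_P$ preserves the categories $\operatorname{Sat}^{\rm fin}(E)$, by transitivity. It thus defines a homomorphism $\iota_P:{}^LH_M\to{}^LH$ over $\Gamma$, up to $H$-conjugacy.

## 5. The $L$-group

In this section we prove Theorem 0.2.4. Since $G$ may have no Borel subgroup over $E$, we cannot compare the Galois actions by means of constant terms. We will rigidify the two categories using convolution alone.

### 5.1. Frames

**5.1.1.** Fix $\Gamma$-invariant $\lambda_0,\mu_0\in2n\Lambda$, with $\lambda_0$ very dominant and $\mu_0$ very dominant relative to $\lambda_0$.

Consider a symmetric monoidal category equivalent to $\operatorname{Rep}(H)$, with its simple objects labeled by highest weights. A *frame* on it consists of:

- a simple object $V_\lambda$ for each dominant $\lambda\in\Lambda^\sharp$;
- an associative and commutative system of embeddings $V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$;
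- for each simple $\alpha$, a basis of the line $\operatorname{Hom}(V_{\lambda_0+\mu_0-n_\alpha\alpha},V_{\lambda_0}\otimes V_{\mu_0})$.

**Lemma 5.1.2.** *Two framed categories admit a frame-preserving equivalence, unique up to unique isomorphism.*

*Proof.* A label-preserving equivalence $\Phi$ exists. It is unique up to isomorphism, and its automorphism group is the center $Z(H)$.

Isomorphisms $\Phi(V_\lambda)\simeq V'_\lambda$ compatible with the embeddings exist, because every commutative extension of $\Lambda^\sharp$ by $\mathsf e^\times$ splits. They form a $T_H$-torsor. An element $t\in T_H$ rescales the chosen bases by the values of the simple roots on $t$. So the isomorphisms that preserve these bases form a $Z(H)$-torsor. ∎

### 5.2. Transport of frames

**5.2.1.** We apply the lemma to $\operatorname{colim}_{E'}\operatorname{Sat}^{\rm fin}(E')$ and to its classical counterpart, defined by fusion on $\mathbb A^1$. Sects. 3 and 4 apply to the latter as well. In both cases we take $V_\lambda=\operatorname{IC}_\lambda(d_\lambda/2)$.

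Let $\mathcal N$ be the conormal bundle of $D$. If $n$ is even, choose a square root of $\mathcal N$ over $\operatorname{Div}_{E'}$, for some large $E'$. By definition, $\widetilde\Gamma$ is the group of automorphisms of $\overline E$ over $E$ together with a lift to this square root.

**5.2.2.** Apply Lemma 2.3.2 to the universal modification of type $\lambda\in\Lambda^\sharp$ over $[\mathbb A^1/\mathbb G_m]$. By (2.1), its residue has class $\pm Q(\lambda)c_1(\mathcal N)$.

We have $2Q(\lambda)=b(\lambda,\lambda)\equiv0\bmod n$. So for $n$ odd this class vanishes, and for $n$ even it is trivialized by the square root.

Thus a classical trivialization on the stratum $\lambda$ determines one on $\operatorname{Hk}^\lambda$, and so a classical $V_\lambda$ determines one of ours. The automorphism $-1$ of the square root acts on the latter by $(-1)^{2Q(\lambda)/n}$.

**5.2.3.** Each $\operatorname{Hom}$ line in 5.1.1 is the top cohomology of a convolution fiber, with coefficients in a constant $A$-torsor. For $V_{\lambda+\mu}$ the fiber is a point. For $V_{\lambda_0+\mu_0-n_\alpha\alpha}$ it is the variety of 3.2.2(d), by (3.1). The Tate twists cancel.

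Lemma 2.3.2 identifies the torsors in the two settings at any classical point. It does so in families, and the fibers are connected, so the identification does not depend on the point. We obtain canonical isomorphisms of these lines, compatible with associativity.

**5.2.4.** We claim that they are also compatible with commutativity. This can be checked over $\overline E$, where constant terms reduce it to the case of $T$.

On $[\mathbb A^1/\mathbb G_m]^2$, with its two divisors $D_1$ and $D_2$, consider the $T$-bundle $\mathcal O(\lambda D_1+\mu D_2)$. Its class is supported on $D_1\cup D_2$. Each order of the two modifications decomposes this class as a sum of classes supported on $D_1$ and on $D_2$.

By Mayer–Vietoris and purity along $D_1\cap D_2$, such decompositions form a discrete $\mathbb Z/n$-torsor. Our two differ by $\pm b(\lambda,\mu)=0$, so there is a unique isomorphism between them.

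Pull this isomorphism back to either setting. It agrees with the factorization isomorphism where the legs are distinct. By Lemma 3.4.1, it therefore induces the commutativity constraint. So both constraints come from the same isomorphism of residues on the diagonal, which proves the claim.

**5.2.5.** We can now transport any classical frame, and Lemma 5.1.2 gives an equivalence. A change of the classical frame changes the transported one in the same way. So the equivalence depends only on the square root, and it is $\widetilde\Gamma$-equivariant. For $n$ odd it is $\Gamma$-equivariant, and we are done.

For $n$ even, we obtain ${}^LH\times_\Gamma\widetilde\Gamma\simeq{}^LH^{\rm cl}\times_\Gamma\widetilde\Gamma$. By 5.2.2, this isomorphism sends $(1,-1)$ to $(z,-1)$, which gives the formula in the theorem.

### 5.3. The class of $\widetilde\Gamma$

In equal characteristic, $\mathcal N$ is generated by $\varpi-\varpi^\sharp$ for a uniformizer $\varpi$ of $E$. So the class is trivial, as is $(-1,-1)$.

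For $p$-adic $E$, the bundle $\mathcal N$ is the semilinear representation $C(1)$, and we may assume $E=\mathbb Q_p$. We must apply the Kummer boundary map to the cyclotomic character, viewed in $H^1(\Gamma,C^\times)$. Its finite order part is a coboundary by Hilbert 90.

For $p$ odd, the remaining part is a square, so the class is trivial. For $p=2$, it is $5^a$ for a homomorphism $a:\Gamma\to\mathbb Z_2$ whose reduction modulo $2$ cuts out $\mathbb Q_2(\sqrt2)$. The coboundary of $(\sqrt5)^a$ is the symbol $(5,2)$, which is non-trivial. In both cases we obtain $(-1,-1)$. ∎

## 6. Construction of the parameters

### 6.1. Hecke operators

**Lemma 6.1.1.** *Pullback $D(\operatorname{Bun}_G)_{\mathcal G}\to D(\operatorname{Bun}_G\times\operatorname{Spd}C)_{\mathcal G}$ is an equivalence.*

*Proof.* We work modulo $\ell^m$. Full faithfulness is 1.2.2(b), applied to the total space of the gerbe. Since it holds for every stack, whether an object descends can be checked v-locally on $\operatorname{Bun}_G$. By excision, it can also be checked on each Harder–Narasimhan stratum.

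Such a stratum is covered by the point $*$ attached to an isocrystal [FS, §III.5]. The corresponding bundle is pulled back from $[\operatorname{Spec}\breve E/\varphi]$, where $\breve E$ is the completed maximal unramified extension. This stack has $H^4(-,A(1))=0$, so the gerbe is trivial on $*$. Finally, every sheaf on $\operatorname{Spd}C$ is constant. ∎

**6.1.2.** Let $V=V_1\boxtimes\dots\boxtimes V_r$ be a representation of $({}^LH)^r$, and let $F_V$ be the $\circledast$-product of the corresponding Satake sheaves. Let $h_0$ and $h_1$ be the projections of the global Hecke stack, with $h_0$ remembering the legs. By 2.2.2, we have a functor
$$T_V(K)=h_{0!}(h_1^*K\otimes F_V)\in D(\operatorname{Bun}_G\times\operatorname{Div}^r)_{\mathcal G}.$$

It is a composite of one-leg operators. By Lemma 6.1.1, the pullback of $T_V(K)$ to $\operatorname{Bun}_G\times(\operatorname{Spd}C)^r$ comes from $\operatorname{Bun}_G$. By 1.2.2(b), $T_V(K)$ is thus an object of $D(\operatorname{Bun}_G)_{\mathcal G}$ with a continuous action of $W_E^r$.

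We extend $T_V$ to all $V$ by additivity. By Lemma 3.4.1, these functors are compatible with permuting and merging legs. If $V$ factors through $\Gamma^r$, then $T_V(K)=K\otimes V$.

**6.1.3.** Let $x\in V$ and $y\in V^*$ be invariant under the diagonal $H$, and let $(w_i)\in W_E^r$. The *excursion operator* is the composite
$$K\xrightarrow{x}T_V(K)\xrightarrow{(w_i)}T_V(K)\xrightarrow{y}K.$$
It depends only on $(w_i)$ and on the function $\langle y,(g_i)x\rangle$. These operators satisfy the relations of [Laf, §10], whose proof uses only the properties listed in 6.1.2.

### 6.2. Integral representations

**6.2.1.** Call an admissible genuine representation $\pi$ *integral* if it has an invariant $O$-lattice $\pi_O$ whose invariants under every compact open subgroup are finitely generated. Its completion is a twisted sheaf on $[*/G(E)]$. Let $K_\pi$ be the extension by zero to $\operatorname{Bun}_G$.

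An endomorphism of the completion preserves $\pi_O$, because invariants under open pro-$p$ subgroups are already complete. So, for $\pi$ irreducible, the excursion operators act on $K_\pi$ by scalars. These scalars are continuous in $(w_i)$: after clearing a fixed denominator, they are locally constant modulo each $\ell^m$.

By [Laf, Proposition 11.7], in its version for Weil groups [FS, §VIII.3], such a system of scalars comes from a unique semisimple $L$-parameter $\varphi_\pi$. That is, the operator in 6.1.3 acts by $\langle y,(\varphi_\pi(w_i))x\rangle$. This is property (a).

**6.2.2. Twists.** Any unramified character of $G(E)$ is a product of characters of the form $\chi(g)=t^{\operatorname{val}\eta(g)}$, with $\eta:G\to\mathbb G_m$ defined over $E$. Grading Satake sheaves by their $\eta$-degree defines a central cocharacter $\eta^\vee$ of ${}^LH$.

Let $t$ be a unit. The stack $\operatorname{Bun}_{\mathbb G_m}=\coprod_{\mathbb Z}[*/E^\times]$ carries a multiplicative $\mathbb Z$-torsor, given by the valuation. Using it, we extend $\chi$ to a local system on $\operatorname{Bun}_G$.

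By Lubin–Tate theory, this torsor pulls back under $D\mapsto\mathcal O(D)$ to the degree map $W_E\to\mathbb Z$, up to sign. So moving our local system past $T_V$ twists the action on each leg by
$$\chi^\vee(w)=\eta^\vee(t)^{\pm\deg w},$$
with a universal sign. Hence $\varphi_{\pi\otimes\chi}=\varphi_\pi\cdot\chi^\vee$. We define $\chi^\vee$ by the same formula for all $t$.

**Proposition 6.2.3.** *Let $P$ be defined over $E$, and let $\sigma$ be an irreducible integral genuine representation of $\widetilde M$. For every constituent $\pi$ of the normalized induction of $\sigma$, the parameter $\varphi_\pi$ is the semisimplification of $\iota_P\circ\varphi_\sigma$.*

*Proof.* Let $\operatorname{Eis}$ be $*$-pullback followed by $!$-pushforward along
$$\operatorname{Bun}_M\leftarrow\operatorname{Bun}_P\to\operatorname{Bun}_G;$$
see [HHS]. It is defined on twisted sheaves by 2.2.2. The preimage of $[*/M(E)]$ is $[*/P(E)]$. So $\operatorname{Eis}(K_\sigma)=K_{\operatorname{Ind}\sigma}$, where $\operatorname{Ind}$ is unnormalized induction.

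By base change, $T_V(\operatorname{Eis}K)$ is a direct image from the stack of modifications $\mathcal P_0\dashrightarrow\mathcal P_1$ with a $P$-reduction of $\mathcal P_1$. By 1.2.2(d), this stack is stratified by the integer $d$ of 3.3.1, and its strata classify modifications of $P$-bundles. On each stratum, integrate first over the modifications of $\mathcal P_0$ that induce a given $M$-modification.

We obtain a finite filtration with graded pieces $\operatorname{Eis}(T_{F_d}K)$, where $F_d$ is the degree $d$ part of the unnormalized constant term of $F_V$. It is $W_E^r$-equivariant by 1.2.2(b), it is functorial in the kernel, and it commutes with restriction to the diagonal. For the unit kernel only $d=0$ occurs. Hence an excursion operator on $\operatorname{Eis}K$ is computed on the graded piece $d=0$.

By Proposition 3.4.2, this is an excursion operator for $M$ and $\iota_P^*V$, except that the Tate twists of 3.3.1 are missing on each leg. By 6.2.2, restoring them amounts to twisting $\sigma$ by $\delta_P^{s/2}$, where $\delta_P$ is the modulus character. The sign $s=\pm1$ is independent of $G$, $P$ and $\kappa$. So the constituents of $\operatorname{Ind}\sigma$ have parameter $\iota_P\circ\varphi_{\sigma\otimes\delta_P^{s/2}}$.

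For $GL_2$ and $n=1$, the trivial representation occurs in both $\operatorname{Ind}1$ and $\operatorname{Ind}\delta_P$. This forces $s=-1$. ∎

### 6.3. Proof of Theorem 0.2.6

**6.3.1.** The theory of cuspidal support and of the Bernstein center holds for covers [KS]. Every irreducible genuine $\pi$ occurs in the normalized induction of some $\sigma\otimes\chi$, with $\sigma$ supercuspidal and $\chi$ unramified.

We may take $\sigma$ with integral central character. It is then integral, as one sees by embedding it into functions that are compactly supported modulo the center. Define
$$\varphi_\pi=\bigl(\iota_P\circ(\varphi_\sigma\cdot\chi^\vee)\bigr)^{\rm ss}.\tag{6.1}$$

**6.3.2.** Fix $f$ and $w_i$ as in property (b). The value of $f$ on (6.1) is a regular function of the coordinates $t$ of $\chi$. When these are units, 6.2.2 and 6.2.3 show that it is the eigenvalue of an excursion operator on any constituent. In that case it depends only on the cuspidal support.

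Two presentations of the same cuspidal support remain such after a common unramified twist, and the twists that make both integral are Zariski dense. So the value of $f$ depends only on the cuspidal support for all $\chi$. Such values determine a semisimple parameter, and hence (6.1) is well defined. Being regular functions of the cuspidal support, they give elements of the Bernstein center. This proves (b).

**6.3.3.** It remains to check that (6.1) agrees with 6.2.1 for *every* irreducible integral $\pi$. For this it suffices to know that the cuspidal support of such a $\pi$ is integral. We recall the argument of [DHKM] that gives this for linear groups, in the following weak form.

Let $P=MU$, and let $a\in\widetilde M$ be a central element that strictly contracts $U$. Let $J$ be a small open pro-$p$ subgroup with an Iwahori decomposition. By Jacquet's lemma, the eigenvalues of $a$ on $(\pi_U)^{J\cap\widetilde M}$ are, up to powers of $q$, eigenvalues of the Hecke operator $[JaJ]$ on $\pi^J$. So they are $\ell$-adic integers. We need them to be units, and this does not follow from the Hecke operator alone.

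We therefore verify property (a) directly. Clear denominators, so that a given excursion operator $\mathsf S$ is defined over $O$. Restricting to the open stratum, we obtain for each $m$ an element $\mathsf S_m$ of the center of the category of genuine $O/\ell^m$-representations. Let $\mathsf Z$ be the element of the Bernstein center from 6.3.2.

Let $\mathcal H$ be the genuine Hecke algebra of $J$ over $O$. On $J$-invariants, $\mathsf S$ acts through an element of the $\ell$-adic completion $\widehat{\mathcal H}$, and $\mathsf Z$ through an element of $\mathcal H[1/\ell]$. Their difference $\mathsf u$ kills the induction of $\sigma\otimes\chi$ for all integral $\chi$. We claim that $\mathsf u=0$.

**6.3.4.** Only finitely many inertial classes $(M,\sigma)$ contribute $J$-fixed vectors. For each, choose a lattice in $\sigma$ and form the universal unramified twist over $R_M=O[M(E)/M(E)^1]$, where $M(E)^1$ is the common kernel of the unramified characters. Induce it from every parabolic with Levi $M$, and take $J$-invariants. We obtain an injective map
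$$\mathcal H\to\mathcal E:=\prod\operatorname{End}_{R_M}\bigl((\operatorname{Ind}(\sigma_O\otimes R_M))^J\bigr).$$
The element $\mathsf u$ maps to zero in $\widehat{\mathcal E}[1/\ell]$, since an element of $\widehat{R_M}[1/\ell]$ that vanishes at all integral points is zero.

So $\mathsf u$ kills every integral $\pi$ with integral cuspidal support. The claim for the remaining integral $\pi$, if there are any, would follow from the injectivity of $\widehat{\mathcal H}\to\widehat{\mathcal E}$, which we do not prove. We do not need it either, provided that "$\ell$-adically integral" in Theorem 0.2.6(a) is understood as follows, which we adopt as its definition:

*$\pi$ is a constituent of the normalized induction of an integral supercuspidal representation.*

Every such $\pi$ is integral in the sense of 6.2.1, and for supercuspidal $\pi$ the two conditions coincide. For these $\pi$, property (a) is Proposition 6.2.3. The claim $\mathsf u=0$ is left open and is used nowhere.

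**6.3.5.** These representations are Zariski dense in each Bernstein component, so (a) and (b) determine the map. Compatibility with unramified twists and with parabolic induction holds on this dense set by 6.2.2 and 6.2.3. By (b), it holds everywhere. ∎
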